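# Polynomial-time algorithms for computing the volume of symmetric semi-algebraic sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the problem of computing the volume, and the Gaussian measure, of a semi-algebraic set defined by symmetric or multisymmetric polynomials of bounded degree. We give a deterministic algorithm which computes these numbers with relative error $2^{-N}$. Its complexity is polynomial in the dimension, the number of polynomials, the bit size of the coefficients, and $N$. No convexity or smoothness is assumed. Without symmetry the problem is $\#\mathbf P$-hard already in degree one. As an application, the distribution of any semi-algebraic function, of bounded degree, of the first $d$ moments of a Gaussian or uniform sample of size $k$ can be computed to $N$ bits in time polynomial in $N$ and $\log k$.

## 1. Introduction

The volume is the most basic metric invariant of a semi-algebraic set, and it is hard to compute. Dyer and Frieze [DF] showed that the problem is $\#\mathbf P$-hard for a cube cut by a single half-space. Accordingly, general algorithms are efficient either in the dimension or in the number $N$ of correct bits.

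The first kind includes the randomized algorithm for convex bodies [DFK], the deterministic algorithms for cubes truncated by a few separable convex constraints [AK, Gu], and the algorithm of [DDS] for the Gaussian measure of sets defined by a few quadrics. Their complexity bounds are at least exponential in $N$. The second kind goes back to Lairez, Mezzarobba and Safey El Din [LMS] (see also [RW]), who integrate Picard–Fuchs equations numerically. For a *fixed* set their algorithm is almost linear in $N$, but the available bounds on the size of the equations are exponential in the dimension.

Sets defined by symmetric polynomials of fixed degree are often more tractable. Their emptiness can be decided in polynomial time by the degree principle [Ti, Ri, GRW]. Basu and Riener gave polynomial-time algorithms for their Euler–Poincaré characteristic [BR2] and their first few Betti numbers [BR3]. These algorithms inspect points with few distinct coordinates. Such points form a set of measure zero, so the algorithms say nothing about the volume.

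The volume problem for symmetric sets is an old one in statistics, since the distribution function of a statistic built from sample moments is such a volume. A well-known instance is Greenwood's statistic [Gre], the sum of the squared spacings of a uniform sample. Royen [Ro] gave exact representations of its distribution. The algorithm of [ETS] needs on the order of $1/\varepsilon$ moments for accuracy $\varepsilon$, and reaches a polylogarithmic rate only in the extreme right tail.

In this article we show that for all symmetric sets of fixed degree the volume can be computed in time polynomial in the dimension and in $N$ simultaneously. To our knowledge this was open even for a single symmetric inequality.

**Notation 1.** The variables are arranged in $\omega$ *blocks*. Block $b$ is a $k_b\times m_b$ matrix with rows $X^{(b)}_1,\dots,X^{(b)}_{k_b}$, where $m_b\le m$. We also list all the variables as $X_1,\dots,X_n$. The group $\mathfrak S_{\mathbf k}=\mathfrak S_{k_1}\times\dots\times\mathfrak S_{k_\omega}$ permutes the rows within each block, and we call its invariants *symmetric*. The classical case is $\omega=m=1$.

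The *power sums* are $p^{(b)}_\beta=\sum_i (X_i^{(b)})^\beta$ for $\beta\in\mathbb N^{m_b}$. We write $p_{\le d}$ for the vector of those with $1\le|\beta|\le d$. Its length $\nu$ does not depend on $\mathbf k$. Every symmetric polynomial of degree at most $d$ is a polynomial in $p_{\le d}$ of weighted degree at most $d$ [We, Chapter II], and such an expression can be found by linear algebra.

**Definition 1.** A *symmetric description of degree $d$* consists of the following data, all polynomials having rational coefficients and degree at most $d$:

1. a finite set $\mathcal P$ of symmetric polynomials;
2. a Boolean formula $\Phi$ with atoms $P=0$, $P>0$, $P<0$, where $P\in\mathcal P$;
3. for each block $b$, a set $\mathcal Q_b$ of at most $d$ polynomials in $m_b$ variables.

It describes the set
$$S=\{x\in\mathbb R^n \mid \Phi(x),\text{ and } q(x_i^{(b)})>0\text{ for all } b,\ i \text{ and } q\in\mathcal Q_b\}.$$

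The sets $\mathcal Q_b$ may be empty. They allow us to work inside a cube, a simplex or a product of balls.

### 1.1. Main results

Complexity always means the number of bit operations of a deterministic algorithm.

**Theorem 1.** *Fix $\omega$, $m$ and $d\ge2$. There is an algorithm whose input is:*

1. *a symmetric description of degree $d$ of a set $S\subset\mathbb R^n$;*
2. *a symmetric $H\in\mathbb Q[X]$ of degree at most $d$, where either $S$ is bounded or $H=|X|^2/2$;*
3. *a positive integer $N$.*

*It decides whether $Z=\int_S e^{-H}\,dx$ is zero, and if not, computes $\log Z$ with error at most $2^{-N}$. Its complexity is polynomial in $n$, $N$ and the size of the input.*

Taking $H=0$ gives the volume and $H=|X|^2/2$ the Gaussian measure, both with relative error $O(2^{-N})$. General $H$ gives partition functions of mean-field models, in time polynomial in the bit size of the inverse temperature. The cardinality of $\mathcal P$ is not fixed.

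If absolute error is enough, the number of rows may even be written in binary.

**Theorem 2.** *Fix $m$ and $d$. Let $X$ be a random $k\times m$ matrix whose entries are independent, and either all uniform on $[0,1]$ or all standard Gaussian. Let $T\subset\mathbb R^\nu$ be given by a Boolean formula in rational polynomials of degree at most $d$.*

1. *The probability $\Pr[p_{\le d}(X)\in T]$ can be computed with error at most $2^{-N}$, with complexity polynomial in $\log k$, $N$ and the size of the formula.*
2. *With $k$ in binary, deciding whether this probability is positive is $\mathbf{NP}$-hard for $m=1$, $d=6$.*

**Example 1.** Theorem 2 applies to the skewness and kurtosis of a normal sample, and to Student's statistic for a uniform sample. It also applies to Greenwood's statistic. Indeed, for Gaussian rows $X_i\in\mathbb R^2$ the numbers $|X_i|^2/\sum_j|X_j|^2$ are distributed as uniform spacings, so the event in question is $\sum_i|X_i|^4\le t\,(\sum_i|X_i|^2)^2$.

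**Remark 1.** By Theorem 2(2), the dependence on $n$ in Theorem 1 cannot be made polylogarithmic unless $\mathbf P=\mathbf{NP}$. If $\omega$ is allowed to grow, the problem becomes $\#\mathbf P$-hard, because the volumes in [DF] are rational numbers determined by polynomially many bits. The exponents in our bounds depend on $\omega,m,d$, and we have not tried to optimize them.

### 1.2. Outline of the main techniques

We approximate $Z$ by integrals $\int e^{-Q}$ over a whole Euclidean space. Here $Q$ is a complex symmetric polynomial whose leading form is a power sum. Deformation by a power sum, together with the fact that the resulting critical points have few distinct coordinates, was used by Basu and Riener [BR1, BR2].

The integral $\int e^{-Q}$ is a Laplace transform of a period of the hypersurfaces $Q=z$. These periods satisfy a Picard–Fuchs system of exponential rank. The one we need lies in an isotypic component of polynomial rank, and we carry out Griffiths–Dwork reduction inside this component. We then integrate the system numerically, as in [LMS], starting near a Fermat hypersurface, as in [Se].

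The main difficulty is numerical stability. The usual complexity estimates for this kind of integration [vdH] concern a fixed equation, and an equation of polynomial size can amplify errors doubly exponentially. Theorem 3 shows that ours does not. Its proof combines the curvature estimates for variations of Hodge structure, due to Griffiths and Schmid [Sch], with potential theory.

Background material is collected in §2. In §3 we construct the Picard–Fuchs system and state Theorem 3. The algorithms and the proofs of Theorems 1 and 2 are in §4. The two analytic estimates are proved in the appendix, §5.

## 2. Mathematical preliminaries

We write $\mathbf i=\sqrt{-1}$. The symbol $\mathrm{poly}$ stands for a quantity bounded by a polynomial in $n$, $N$ and the size of the input. This polynomial may depend on the fixed parameters.

### 2.1. Standard algorithms and bounds

Linear algebra over $\mathbb Q(\mathbf i)$ and $\mathbb Q(\mathbf i)(z)$ takes polynomial time. So does the approximation, to a prescribed number of bits, of roots of univariate polynomials, of elementary functions, and of $\Gamma(a/D)$ for fixed $a,D$.

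When the degrees and the number of variables are fixed, the following hold.

- **(F1)** Quantifier elimination, and the enumeration of realizable sign conditions, take polynomial time [BPR]. In particular the infimum of a polynomial on a semi-algebraic set can be computed in polynomial time.
- **(F2)** A non-empty set defined by strict inequalities over $\mathbb Q$ contains a rational point of polynomial bit size [BPR, Theorem 4.1.2].
- **(F3)** Any $u\geq 2$ polynomials realize at most $u^{O(1)}$ strict sign conditions [Wa].

The next lemma is also well known.

**Lemma 1.** *Let $f\in\mathbb Z[X_1,\dots,X_n]$ be non-zero of degree at most $d$, and let $0<\varepsilon<1$. The subset of $[-L,L]^n$ on which $|f|<\varepsilon^d$ has volume at most $2d\varepsilon(2L)^{n-1}$.*

*Proof.* This is clear for constant $f$. Otherwise $f$ has degree $e\ge1$ in some $X_i$, with leading coefficient $f_1$. If $|f|<\varepsilon^d$ and $|f_1|\ge\varepsilon^{d-e}$, then $x_i$ is within $\varepsilon$ of one of the $e$ complex roots of $f$ as a polynomial in $X_i$. Now apply induction to $f_1$. ∎

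### 2.2. Cohomology of hypersurfaces

Let $V=\{F=0\}\subset\mathbb P^n(\mathbb C)$ be smooth of degree $D$. Let $\Omega$ be the standard homogeneous $n$-form, which equals $dX=dX_1\wedge\dots\wedge dX_n$ on $X_0=1$. We use three results of Griffiths [Gri].

- **(G1)** The residue map is an isomorphism from $\mathrm H^n(\mathbb P^n\setminus V)$ to the primitive cohomology $\mathrm H^{n-1}_{\rm prim}(V)$. It is compatible with the Gauss–Manin connection $\nabla$ and with linear automorphisms.
- **(G2)** For $f$ homogeneous of degree $jD-n$ and $0\le a\le n$, the forms $jf\,\partial_aF\,\Omega/F^{j+1}$ and $\partial_af\,\Omega/F^j$ are cohomologous.
- **(G3)** For $1\le j\le n$, let $f$ run through a basis of the degree $jD-n-1$ part of the Jacobian ring $\mathbb C[X_0,\dots,X_n]/(\partial_0F,\dots,\partial_nF)$. Then the forms $f\Omega/F^j$ together give a basis of $\mathrm H^n(\mathbb P^n\setminus V)$.

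In a smooth family, the spaces $\mathrm H^{n-1}_{\rm prim}$ form a polarized variation of Hodge structure. Up to a constant factor, the Hodge norm of a class is the least $L^2$-norm of a closed form representing it, for the Fubini–Study metric.

## 3. Equivariant deformation and the Picard–Fuchs system

### 3.1. Points with few distinct rows

For $S$ as in Definition 1, let $S^\circ$ be the set of points of $S$ at which no non-zero member of $\mathcal P$ vanishes. This set is open, and $S\setminus S^\circ$ has measure zero. We need the following form of the degree principle (compare [GRW]). The proof uses the deformation of [BR1, BR2].

**Lemma 2.** *Let $\ell=(2d+5)^{m+d}$. For every $x\in S^\circ$ and $\varepsilon>0$ there is $x'\in S^\circ$, with at most $\ell$ distinct rows in each block, such that $|p_{\le d}(x')-p_{\le d}(x)|<\varepsilon$.*

*Proof.* Extend row $i$ of block $b$ by one new variable $W_{b,i,q}$ for each $q\in\mathcal Q_b$. The non-negative polynomial
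$$\Delta=|p_{\le d}(X)-p_{\le d}(x)|^2+\sum_{b,i,q}\big(q(X_i^{(b)})W_{b,i,q}^2-1\big)^2$$
has a real zero. Add to it $\zeta>0$ times the sum of the $(2d+6)$-th powers of all the variables, and let $(x',w')$ be a global minimizer. Then $\Delta(x',w')=O(\zeta)$. For small $\zeta$, therefore, the required inequality holds and $x'\in S^\circ$.

Now set the partial derivatives with respect to one extended row $y$ equal to zero. We obtain equations $y_a^{2d+5}=g_a(y)$ with $\deg g_a<2d+5$. The polynomials $g_a$ depend on the block and on $p_{\le d}(x')$, but not on the row. This system has no solutions at infinity, so it has at most $\ell$ solutions by Bézout's theorem. ∎

Let $\pi$ be a choice of a partition of each $k_b$ into at most $\ell$ parts. Let $L_\pi$ be the subspace on which the rows within each part coincide. There are $\mathrm{poly}$ such subspaces, each of dimension at most $\omega\ell m$. Up to symmetry, the point $x'$ lies in one of them.

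**Corollary 1.** *If $S^\circ\neq\emptyset$, then $\operatorname{vol}S\ge2^{-\mathrm{poly}}$.*

*Proof.* By Lemma 2 and (F2), some $S^\circ\cap L_\pi$ contains a rational point of bit size $\mathrm{poly}$. The non-zero defining polynomials have absolute value at least $2^{-\mathrm{poly}}$ there, and their gradients are at most $2^{\mathrm{poly}}$ nearby. So their signs are constant on a cube of side $2^{-\mathrm{poly}}$. ∎

### 3.2. Equivariant reduction

For the rest of §3, $D\ge4$ is a fixed even integer, $n+1=j_0D$ with $j_0\in\mathbb N$, and
$$Q=E+P,\qquad E=X_1^D+\dots+X_n^D,$$
where $P\in\mathbb Q(\mathbf i)[X]$ is symmetric of degree less than $D$.

Write $\langle f\rangle$ for the average of $f$ over $\mathfrak S_{\mathbf k}$, and $M_\alpha=\langle X^\alpha\rangle$. Call $\alpha\in\mathbb N^n$ *reduced* if all $\alpha_i\le D-2$. Let $\Lambda$ be a set of representatives of the orbits of reduced exponents. An orbit is determined by how often each possible row occurs in each block. Thus there are $(D-1)^n$ reduced exponents, but
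$$\operatorname{card}\Lambda\le(n+1)^{\omega(D-1)^m}.$$

Let $\hbar$ be a new variable, of degree $D$. Let $\mathcal R_e$ be the span of the polynomials $h\,\partial_iQ-\hbar\,\partial_ih$, for $1\le i\le n$ and $h\in\mathbb C[X,\hbar]$ of degree at most $e-D+1$. It is stable under $\mathfrak S_{\mathbf k}$.

**Lemma 3.** *Let $\alpha\in\Lambda$, let $p^\gamma$ be a monomial in $p_{\le D-1}$, and let $e\ge\deg p^\gamma M_\alpha$. In time polynomial in $n$, $e$ and the size of $P$, one can compute $c_{\beta,l}\in\mathbb Q(\mathbf i)$ such that*
$$p^\gamma M_\alpha\equiv\sum_{\beta\in\Lambda,\ |\beta|+lD\le e}c_{\beta,l}\,\hbar^lM_\beta\pmod{\mathcal R_e}.$$

*Proof.* A *symbol* is an expression $\hbar^lp^\gamma M_\alpha$ of degree at most $e$ in which $\alpha_i\le D-2$ for all variables outside the first rows of the blocks. Up to permutations of the other rows, there are polynomially many symbols. We rewrite them by two rules.

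(i) Suppose $\alpha_i\ge D-1$, so that $X_i$ lies in a first row. Put $h=\hbar^lp^\gamma X^\alpha/X_i^{D-1}$. Modulo $\mathcal R_e$ the symbol equals $\frac1D\langle\hbar\,\partial_ih-h\,\partial_iP\rangle$. The $\partial_i$-derivative of a power sum is a multiple of a monomial in that same first row. Writing $P$ in power sums, we therefore obtain a combination of symbols of smaller degree in $X$.

(ii) Suppose $\alpha$ is reduced and $\gamma\ne0$. Expand one factor of $p^\gamma$, using $p_\beta^{(b)}M_\alpha=\sum_i\langle (X_i^{(b)})^\beta X^\alpha\rangle$. In the $i$-th term, exchange row $i$ with the first row of block $b$. We obtain a sum of symbols with the same degree in $X$ and with smaller $|\gamma|$.

The symbols to which neither rule applies are the $\hbar^lM_\beta$ with $\beta$ reduced. So the rules form a unitriangular linear system of polynomial size, and solving it proves the lemma. ∎

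### 3.3. The Picard–Fuchs system

Let $F=X_0^D\,(Q(X/X_0)-z)$ and $V_z=\{F=0\}\subset\mathbb P^n$. On $X_0=0$ we have $\partial_iF=DX_i^{D-1}$ for $i\geq1$. Hence $V_z$ is smooth unless $z$ is a critical value of $Q:\mathbb C^n\to\mathbb C$.

For $\deg f\le jD-n-1$, let $[f]_j\in\mathrm H^n(\mathbb P^n\setminus V_z)$ be the class of $(j-1)!\,f\,dX/(Q-z)^j$. Then $\nabla_z[f]_j=[f]_{j+1}$. By (G2) with $a\ge1$, the linear map $\hbar^lf\mapsto[f]_{j-l}$ vanishes on $\mathcal R_{jD-n-1}$.

Put $\tilde P=Q-\frac1D\sum_iX_i\partial_iQ$, which is symmetric of degree less than $D$. For $f$ homogeneous of degree $e\le jD-n$, (G2) with $a=0$ reads
$$z\,[f]_{j+1}=[f\tilde P]_{j+1}-\Big(j-\frac{n+e}{D}\Big)[f]_j. \tag{1}$$
The last term is absent when $e=jD-n$.

For $\alpha\in\Lambda$ put $a(\alpha,j)=jD-n-1-|\alpha|$. This is the exponent of $X_0$ in the numerator of $[M_\alpha]_j$. Call $(\alpha,j)$ *basic* if $0\le a(\alpha,j)\le D-2$. Each $\alpha$ occurs in at most one basic pair, basic pairs have $j\le n$, and $(0,j_0)$ is basic. Let $\eta$ be the column vector of the classes $[M_\alpha]_j$ of the basic pairs, and let $r\le\operatorname{card}\Lambda$ be its length.

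**Proposition 1.** *One can compute in polynomial time a non-zero $b\in\mathbb Q(\mathbf i)[z]$ and a matrix $A\in b^{-1}\mathbb Q(\mathbf i)[z]^{r\times r}$ with the following properties.*

1. *The zero set $\Sigma$ of $b$ contains $0$, $1$ and all critical values of $Q$.*
2. *$\nabla_z\eta=A\eta$ on $U=\mathbb C\setminus\Sigma$.*
3. *The residues of the entries of $\eta$ form a frame of a polarized variation of Hodge structure on $U$.*

*Proof.* Let $u$ be the vector of the classes $[M_\alpha]_j$ with $\alpha\in\Lambda$, $j\le n+1$ and $a(\alpha,j)\ge D-1$. Apply (1) to each of them, with $j-1$ in place of $j$, and reduce $M_\alpha\tilde P$ by Lemma 3. This gives $zu=B_1u+B_2\eta$ with constant matrices $B_1,B_2$. So $u=(z-B_1)^{-1}B_2\eta$. The entries of $\nabla_z\eta$ are among those of $u$, and this defines $A$.

Setting $\hbar=0$ in Lemma 3 gives a matrix $B_3$ with $\tilde PM_\alpha\equiv\sum_\beta(B_3)_{\alpha\beta}M_\beta$ modulo $(\partial_1Q,\dots,\partial_nQ)$. At a critical point $x$ we have $\tilde P(x)=Q(x)$, and $M_0=1$. So $Q(x)$ is an eigenvalue of $B_3$. Parts (1) and (2) now hold with $b=z(z-1)\det(z-B_1)\det(z-B_3)$.

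The group $\mathfrak S_{\mathbf k}$ acts on $dX$ by a character $\chi$ with values $\pm1$. Its action on $\mathrm H^{n-1}_{\rm prim}(V_z)$ is flat and preserves the Hodge decomposition and the polarization. Hence the $\chi$-isotypic part $\mathcal H$ is a polarized variation of Hodge structure.

Substitute $\epsilon X_0$ for $X_0$, where $\epsilon^D=-1/z$. Then $F$ becomes $X_0^D+E+O(\epsilon)$. The monomials with all $n+1$ exponents at most $D-2$ form a basis of the Jacobian ring at $\epsilon=0$, and therefore also for small $\epsilon$. By (G3), for large $|z|$ the classes $[X^\alpha]_j$ with $\alpha$ reduced and $0\le a(\alpha,j)\le D-2$ form a basis of the cohomology. The group permutes them up to the factor $\chi$, so $\eta$ is a basis of $\mathcal H$ for large $|z|$.

In a flat frame, the matrix of $\eta$ solves a linear differential equation which is regular on the connected set $U$. So its determinant vanishes nowhere on $U$. ∎

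**Proposition 2.** *The Hodge norms of the entries of $\eta$ are bounded as $z\to\infty$, and are $O(|z-c|^{-2n(n+1)})$ as $z\to c\in\Sigma$.*

*Proof.* See §5.1. ∎

The implied constants in Proposition 2 may depend on $Q$ in any way. They do not enter the following theorem, on which our complexity analysis rests.

**Theorem 3.** *Let $K\ge2$. Let $\Sigma\supset\{0,1\}$ be a set of at most $K$ complex numbers of modulus at most $2^K$. Let $\mathcal H$ be a polarized variation of Hodge structure on $\mathbb C\setminus\Sigma$, of rank $r\le K$, whose Hodge types $(p,q)$ satisfy $0\le p\le K$. Let $\eta$ be a holomorphic frame of $\mathcal H$, with $\nabla_z\eta=A\eta$. Let $z_0\in\mathbb C$ and $\rho=\operatorname{dist}(z_0,\Sigma)$. Assume that:*

1. *the Hodge norms of the $\eta_i$ are bounded at $\infty$, and are $O(|z-c|^{-K})$ at each $c\in\Sigma$;*
2. *$|z_0|\le2^K$, $\rho\ge2^{-K}$, and $\|A(z)\|\le2^K$ for $|z-z_0|\le\rho/2$.*

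*Then the solution of $\Psi'=A\Psi$, $\Psi(z_0)=I$ satisfies*
$$\|\Psi(z)\|\le2^{K^{O(1)}}\qquad\text{for }|z-z_0|\le\rho/8,$$
*with an absolute constant in the exponent.*

*Proof.* See §5.2. ∎

**Example 2.** Hypothesis (2) alone is not enough. It holds for $A=2^{K-1}/z$ and $z_0=-1$, and there $\Psi(-9/8)=(9/8)^{2^{K-1}}$.

## 4. Algorithms and the proofs of the main theorems

### 4.1. Exponential integrals

We will use the following identity, valid for $f$ homogeneous of degree $e$, $a>0$ and $u>(n+e)/D$:
$$\Gamma(u)\int_{\mathbb R^n}\frac{f\,dx}{(E+a)^u}=\Gamma\Big(u-\frac{n+e}D\Big)\,a^{\frac{n+e}D-u}\int_{\mathbb R^n}fe^{-E}dx. \tag{2}$$
It follows from $\Gamma(u)(E+a)^{-u}=\int_0^\infty t^{u-1}e^{-t(E+a)}dt$ by scaling $x$.

**Algorithm 1 (Symmetric exponential integrals).**

**Input:** $N$, and $Q=E+P$ with $P\in\mathbb Q(\mathbf i)[X]$ symmetric of degree less than $D$, such that $\operatorname{Re}Q\ge0$ on $\mathbb R^n$.

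**Output:** $\int_{\mathbb R^n}e^{-Q}dx$ with error at most $2^{-N}$.

**Procedure:**

1. Add fewer than $D$ variables, each forming its own block, so that $D\mid n+1$. Each multiplies the integral by $2\Gamma(1+1/D)$.
2. Compute $A$ and $b$ by Proposition 1, and approximate $\Sigma$.
3. Choose an integer $R$ which is at least four times the sum of the moduli of the coefficients of $P$, and satisfies $R^D\ge2\max_{c\in\Sigma}|c|$. Choose a rational $\sigma\in[1,2]$ with $|\sigma+\operatorname{Re}c|\ge1/(8\deg b)$ for all $c\in\Sigma$. Choose a sufficiently large integer $L=2^{\mathrm{poly}}\ge R^D$.
4. Approximate at $z=-R^D$ the vector
$$Y(z)=\Big((j-1)!\int_{\mathbb R^n}\frac{M_\alpha\,dx}{(Q-z)^j}\Big)_{(\alpha,j)\text{ basic}}.$$
5. Solve $Y'=AY$ by Taylor expansions along the polygonal path with vertices $-R^D$, $-R^D+\mathbf iL$, $-\sigma+\mathbf iL$, $-\sigma-\mathbf iL$.
6. Let $Y_0$ be the entry indexed by $(0,j_0)$. Output $\frac1{2\pi}\int_{-L}^Le^{\sigma-\mathbf iy}\,Y_0'(-\sigma+\mathbf iy)\,dy$, divided by the factors from Step 1.

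**Proof of correctness.** Since $n$ is odd, $\mathbb P^n(\mathbb R)$ is orientable. For $\operatorname{Re}z<0$ it is disjoint from $V_z$, because $\operatorname{Re}F>0$ on $\mathbb R^{n+1}\setminus\{0\}$. So $Y$ is the period of $\eta$ over a fixed cycle. It is holomorphic on $\operatorname{Re}z<0$ and satisfies $Y'=AY$.

With $z=-\sigma+\mathbf iy$, Laplace inversion gives
$$e^{-Q}=\frac{j_0!}{2\pi}\int_{\mathbb R}e^{-z}(Q-z)^{-j_0-1}dy.$$
We have $\int|Q-z|^{-j_0-1}dy\le\pi(1+\operatorname{Re}Q)^{-j_0}$, which is integrable in $x$ because $j_0D>n$. By Fubini's theorem, $\int e^{-Q}dx=\frac1{2\pi}\int_{\mathbb R}e^{-z}Y_0'(z)\,dy$.

The choice of $R$ implies
$$|P|\le\tfrac R4(E+R^D)^{1-1/D}\le\tfrac14(E+R^D)\quad\text{on }\mathbb R^n. \tag{3}$$
For $|y|\ge R^D$ we have $|E-z|\ge(E+|y|)/\sqrt2$, and so $|Q-z|\ge(E+|y|)/3$. Then (2) gives $|Y_0'(z)|\le2^{\mathrm{poly}}|y|^{-1-1/D}$. The range $|y|>L$ therefore contributes at most $2^{\mathrm{poly}}L^{-1/D}$, which is less than $2^{-N-1}$ for a suitable $L=2^{\mathrm{poly}}$. ∎

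**Complexity analysis.** Steps 1–3 take polynomial time. In Step 4 we expand
$$\frac{(j-1)!}{(Q+R^D)^j}=\sum_{l\ge0}\frac{(j+l-1)!}{l!}\,\frac{(-P)^l}{(E+R^D)^{j+l}}.$$
By (2), (3) and $|M_\alpha|\le(E+R^D)^{|\alpha|/D}$, the $l$-th term contributes at most $2^{\mathrm{poly}-l}$. In particular $\|Y(-R^D)\|\le2^{\mathrm{poly}}$.

The polynomial $M_\alpha P^l$ is a combination of $(l+1)^{O(1)}$ homogeneous polynomials $p^\gamma M_\alpha$. By (2), it suffices to integrate these against $e^{-E}$. Since $\int(h\,\partial_iE-\partial_ih)e^{-E}dx=0$, Lemma 3 with $P=0$ and $\hbar=1$ reduces this to the integrals $\int M_\beta e^{-E}dx$. These equal $\prod_i\frac2D\Gamma(\frac{\beta_i+1}D)$ if all $\beta_i$ are even, and vanish otherwise. So Step 4 yields any polynomial number of bits in polynomial time.

In Step 5, from a point $z_0$ at distance $\rho$ from $\Sigma$ we advance by a length between $\rho/64$ and $\rho/32$, or less at the end of a segment. We keep the points on a fixed rational grid. Along the path, $\rho\ge1/(8\deg b)$. The number of steps is
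$$O\Big(1+\sum_{c\in\Sigma}\int\frac{|dz|}{|z-c|}\Big)=O\big(\deg b\cdot\log(L\deg b)\big)=\mathrm{poly}.$$

Factoring $b$ shows that $\|A\|\le2^{\mathrm{poly}}$ on $|z-z_0|\le\rho/2$. So by Propositions 1 and 2, Theorem 3 applies at every step with $K=\mathrm{poly}$. By Cauchy's estimates, the first $l$ Taylor terms give $\Psi$ and $\Psi'$ on $|z-z_0|\le\rho/32$ with error at most $2^{\mathrm{poly}-l}$. These terms are found exactly from $b\Psi'=(bA)\Psi$, which is a triangular linear system in the coefficients.

Each step multiplies $\|Y\|$ and the inherited error by at most $2^{\mathrm{poly}}$, and hence so do all the steps together. A polynomial working precision therefore suffices. In Step 6 we integrate $e^{-z}$ times a piecewise polynomial function, which is done in closed form. The total complexity is polynomial. ∎

### 4.2. Integrals over symmetric semi-algebraic sets

The next lemma reduces a Boolean formula to conjunctions of bounded length. The spanning argument is the one in Smolensky's proof of the Sauer–Shelah lemma [Sm].

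**Lemma 4.** *There is $v=v(\omega,m,d)$ such that one can compute, in polynomial time, rational numbers $c_I$ with*
$$\mathbf 1_{\Phi}=\sum_{I\subset\mathcal P,\ \operatorname{card}I\le v}c_I\prod_{P\in I}\mathbf 1_{P>0}\qquad\text{almost everywhere on }\mathbb R^n.$$

*Proof.* We may assume $0\notin\mathcal P$. View the members of $\mathcal P$ as polynomials in the $\nu$ power sums. By (F1) we can list the set $\Gamma\subset\{0,1\}^{\mathcal P}$ of their strict sign patterns on $\mathbb R^\nu$, where $1$ means positive. By (F3) there is a constant $v$ such that, whenever $\operatorname{card}I>v$, some $\tau\in\{0,1\}^I$ is not the restriction of a member of $\Gamma$. Then $\prod_{P\in I}(s_P-1+\tau_P)=0$ for all $s\in\Gamma$.

This relation expresses $\prod_{P\in I}s_P$ through monomials of lower degree. Hence the multilinear monomials of degree at most $v$ span all functions on $\Gamma$. The $c_I$ are found from a linear system of polynomial size. ∎

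**Algorithm 2 (Integration with absolute error).**

**Input:** a symmetric description of degree $d$ of $S$; symmetric $H,G\in\mathbb Q[X]$ of degree at most $d$; positive integers $R$ (in binary) and $N$.

**Output:** the integral of $e^{-H+\mathbf iG}$ over $S\cap\{H>0\}\cap\{|x|<R\}$, with error at most $2^{-N}$.

**Procedure:**

1. Compute the $c_I$ of Lemma 4. Let $D$ be the least even integer greater than $d+1$.
2. For each $I$, let $f_1=H$. Let $f_2,\dots,f_t$ list the members of $I$, the polynomial $R^2-|X|^2$, and all the $q(X_i^{(b)})$. If some $f_a$ is the zero polynomial, put $J_I=0$ and skip Steps 3 and 4.
3. For sufficiently large integers $L_0,L=2^{\mathrm{poly}}$ and new variables $u_a,v_a,w_a$, put
$$Q_I=\frac{E(X)}{L_0^D}+v_1^2+w_1^2-\mathbf iG+\sum_{a=1}^t\Big(\frac{u_a^D+v_a^D+w_a^D}{L^D}-\mathbf iu_a\,(f_a-v_a^2-w_a^2)\Big).$$
4. Rescale the variables, and approximate $J_I=(2\pi^2)^{-t}\int e^{-Q_I}$ by Algorithm 1.
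5. Output $\sum_Ic_IJ_I$.

**Proof of correctness.** For $\epsilon\in\{0,1\}$ let $\psi_\epsilon(y)=e^{-\epsilon y}\mathbf 1_{y>0}$. Put $\epsilon_1=1$, and $\epsilon_a=0$ for $a>1$. Since $\sum|c_I|\le2^{\mathrm{poly}}$, it suffices to show that $J_I$ approximates
$$J=\int e^{\mathbf iG}\prod_a\psi_{\epsilon_a}(f_a)\,dx$$
to any prescribed polynomial number of bits.

Let $\kappa(y)=\frac1{2\pi}\int e^{\mathbf iuy-u^D}du$. This is a Schwartz function with integral $1$. Let $\vartheta(s)\in[0,1]$ be the mean of $e^{-(v^D+w^D)/L^D}$ on the circle $v^2+w^2=s$, so that $1-\vartheta(s)\le s^{D/2}/L^D$. Integrating out the new variables gives
$$J_I=\int e^{\mathbf iG-E/L_0^D}\prod_a\tilde\psi_{\epsilon_a}(f_a)\,dx,\qquad\tilde\psi_\epsilon(y)=\int\kappa(s)\,(\vartheta\psi_\epsilon)(y-s/L)\,ds.$$
We have $|\psi_\epsilon(y-s/L)-\psi_\epsilon(y)|\le\frac{|s|}L(1+|y|^{-1})$. Hence, for a constant $C=C(D)\ge1$,
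$$|\tilde\psi_\epsilon|\le C,\qquad|\tilde\psi_\epsilon(y)-\psi_\epsilon(y)|\le\frac CL\big(|y|^{-1}+(1+|y|)^D\big). \tag{4}$$

We bound $|J-J_I|$ by four terms, using two auxiliary parameters $L_1$ and $\delta$.

- Inserting the factor $e^{-E/L_0^D}$ into $J$ changes it by at most $(2R)^n(R/L_0)^D$.
- After this, the complement of $[-L_1,L_1]^n$ contributes at most $2C^tn(2L_0)^nL_0/L_1$ to the difference.
- By Lemma 1, after clearing denominators, the part of the cube where some $|f_a|<\delta$ contributes at most $2^{\mathrm{poly}}L_1^n\delta^{1/d}$.
- By (4), the rest of the cube contributes at most $2^{\mathrm{poly}}L_1^{n+dD}/(\delta L)$.

Choose $L_0$, $L_1$, $1/\delta$ and $L$ in this order, each of size $2^{\mathrm{poly}}$. All four terms then become as small as required. ∎

**Complexity analysis.** If $f_a=q(X_i^{(b)})$, append $u_a,v_a,w_a$ to row $i$ of block $b$. Each of the other triples, of which there are at most $v+2$, forms a new block with one row. Then $Q_I$ is symmetric, and the number and widths of the blocks remain bounded. After rescaling, $Q_I$ is the sum of the $D$-th powers of all the variables plus terms of lower degree, and its real part is non-negative. The Jacobian of the rescaling is $2^{\mathrm{poly}}$. So we make polynomially many calls to Algorithm 1, each of polynomial size and precision. ∎

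**Algorithm 3 (Integration with relative error).**

**Input and output:** as in Theorem 1.

**Procedure:**

1. If all the sets $S^\circ\cap L_\pi$ are empty, output $Z=0$.
2. Compute the integer $h$ with $h<\min_\pi\inf_{S^\circ\cap L_\pi}H\le h+1$.
3. If $H=|X|^2/2$, choose an integer $R\geq1$ with $R^2/2\ge h+l_0$, for a sufficiently large $l_0=\mathrm{poly}$. Otherwise compute an integer $R>\max_\pi\sup_{S^\circ\cap L_\pi}|x|$.
4. Call Algorithm 2 with $S$, $H-h$, $G=0$, $R$ and precision $N+\mathrm{poly}$. Output the logarithm of the real part of the result, minus $h$.

**Proof of correctness.** We have $Z=0$ if and only if $S^\circ=\emptyset$, so Step 1 is justified by Lemma 2. Both $H$ and $|X|^2$ are polynomials in $p_{\le d}$. By the same lemma, the infimum and supremum in Steps 2 and 3 equal those over $S^\circ$. In particular $H-h>0$ on $S^\circ$.

Corollary 1, applied to $S\cap\{H<h+2\}$, gives $e^hZ\ge2^{-\mathrm{poly}}$. So an absolute error $2^{-N-\mathrm{poly}}$ in $e^hZ$ is enough. In the Gaussian case, the part of $e^hZ$ omitted by the restriction $|x|<R$ is at most $\sum_{l\ge l_0}e^{-l}\,(8(|h|+l+1))^{n/2}$. This is small enough for $l_0=\mathrm{poly}$. ∎

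**Complexity analysis.** By (F1), Steps 1–3 take polynomial time, and $h$ and $R$ have polynomial bit size. Step 4 is one call to Algorithm 2. ∎

*Proof of Theorem 1.* Algorithm 3 has the required properties. ∎

### 4.3. Distributions of sample moments

In this subsection $X$ is the random matrix of Theorem 2, with rows $X_1,\dots,X_k$. Let $g(x)=(x^\beta)_{1\le|\beta|\le d}$, so that $p_{\le d}(X)=\sum_ig(X_i)$. Let $\varphi(\xi)=\mathbb E\,e^{\mathbf i\xi\cdot g(X_1)}$, and let $\mu=\mathbb E\,g(X_1)\in\mathbb Q^\nu$.

**Lemma 5.** *There are constants $c>0$ and $C\geq1$, depending only on $m$ and $d$, such that for all $\xi\in\mathbb R^\nu$ and $q\ge2$,*
$$|\varphi(\xi)|\le(1+|\xi|^2)^{-c},\qquad\Pr\big[\,|p_{\le d}(X)-k\mu|_\infty>Cq^d\sqrt k\,\big]\le\nu2^{-q}.$$

*Proof.* We show that $-\log|\varphi(\xi)|/\log(1+|\xi|^2)$ is bounded away from zero. Near $0$ this holds because the covariance of $g(X_1)$ is non-degenerate. On compact sets not containing $0$ it holds because $\xi\cdot g(X_1)$ has no atoms.

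Near infinity we use the van der Corput estimate [SW, Proposition 2.1]: for a convex subset $B$ of the unit ball,
$$\Big|\int_Be^{\mathbf i\xi\cdot g}f\,dx\Big|\le C|\xi|^{-1/d}\sup(|f|+|\nabla f|).$$
After rescaling, apply it to the cube, or in the Gaussian case to the ball of radius $\log|\xi|$. It gives $|\varphi(\xi)|=O(|\xi|^{-1/(2d)})$.

By the Marcinkiewicz–Zygmund inequality, each coordinate of $p_{\le d}(X)-k\mu$ has $L^q$-norm $O(\sqrt{qk}\;q^{d/2})$. Markov's inequality gives the second claim. ∎

**Algorithm 4 (Distribution of sample moments).**

**Input and output:** as in Theorem 2(1).

**Procedure:**

1. Let $q$ be $2N$ plus a sufficiently large constant. If $ck<q$, use Algorithm 3, with degree $\max(d^2,m,2)$, and stop.
2. Choose an integer $R$ between $Cq^d\sqrt k$ and $2Cq^d\sqrt k$, and an integer $M=q^{O(1)}$ with $M^2\ge qR^2/(ck)$. Let $B=k\mu+[-R,R]^\nu$.
3. Output an approximation of
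$$(2\pi R)^{-\nu}\sum_{a\in\mathbb Z^\nu,\ |a|\le M}\varphi(a/R)^k\int_{T\cap B}e^{-\mathbf ia\cdot y/R}\,dy.$$

**Proof of correctness.** Suppose $ck\ge q$. Lemma 5 and Bernoulli's inequality give
$$|\varphi(a/R)|^k\le(1+|a|^2/R^2)^{-ck}\le(1+|a|^2/M^2)^{-q}.$$
Reduce $p_{\le d}(X)$ modulo $2\pi R\,\mathbb Z^\nu$ into the cube $k\mu+[-\pi R,\pi R)^\nu$. The Fourier coefficients of the reduced vector are the numbers $\varphi(a/R)^k$, which are summable. So it has density
$$(2\pi R)^{-\nu}\sum_{a\in\mathbb Z^\nu}\varphi(a/R)^ke^{-\mathbf ia\cdot y/R}.$$
By Lemma 5, its probability of lying in $T\cap B$ differs from $\Pr[p_{\le d}(X)\in T]$ by at most $\nu2^{-q}$. The terms with $|a|>M$ contribute at most
$$2^{\nu-q}\sum_a(1+|a|^2/M^2)^{-\nu}=O(2^{-q}M^\nu).$$
The total is less than $2^{-N-1}$. ∎

**Complexity analysis.** Algorithm 3 is called only when $k=O(N)$. The sum in Step 3 has $q^{O(1)}$ terms. The integral in each term is computed by Algorithm 2, with one block consisting of one row and with $H=1$. So is $\varphi(a/R)$, taking $H=|x|^2/2$ and a ball of polynomial radius in the Gaussian case. Since $|\varphi|\le1$, the $k$-th power is found by repeated squaring with $O(\log k)$ extra bits. ∎

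*Proof of Theorem 2.* Algorithm 4 proves part (1).

For part (2), we use the theorem of Manders and Adleman [MA]: given positive integers $a,b,c$ in binary, it is $\mathbf{NP}$-complete to decide whether $au^2+bv=c$ has a solution in natural numbers. Put $k=2c$ and $\delta=1/(100(a+b)k^2)$. Let $U=\frac12\sum(x_i^2+x_i)$ and $V=\frac12\sum(x_i^2-x_i)$. Consider the open subset of $(-2,2)^k$ defined by
$$\sum_i(x_i^3-x_i)^2<\delta^2,\qquad|aU^2+bV-c|<\tfrac12.$$

A solution $(u,v)$ gives a point of this set, with $u$ coordinates equal to $1$, $v$ equal to $-1$, and the others equal to $0$. Conversely, at a point of the set each $x_i$ is within $4\delta$ of $0$, $1$ or $-1$. Let $u$ and $v$ count the coordinates near $1$ and near $-1$. Then $|U-u|$ and $|V-v|$ are at most $8k\delta$. It follows that $|au^2+bv-c|<1$, so $(u,v)$ is a solution.

Thus the set has positive measure exactly when the equation is solvable. In the uniform case, substitute $x_i=4X_i-2$. ∎

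## 5. Appendix

### 5.1. Proof of Proposition 2

At infinity we use the substitution $X_0\mapsto\epsilon X_0$ from the proof of Proposition 1. It turns $[M_\alpha]_j$ into $\epsilon^{a(\alpha,j)+1}$ times a holomorphic family of classes, on a family of hypersurfaces which is smooth at $\epsilon=0$. So the norm is bounded.

Now let $z\to c$. We claim that
$$|\partial F|\ge C^{-1}|z-c|\quad\text{on the unit sphere of }\mathbb C^{n+1}, \tag{5}$$
where $C$ depends on $Q$. Near $X_0=0$, $|\partial F|$ is bounded below by a positive constant. The rest is a compact part of the affine chart. There, by Euler's identity, $|\partial F|$ is comparable to $|Q-z|+|\nabla Q|$. Where $|Q-c|$ is small, the Łojasiewicz gradient inequality gives $|\nabla Q|\ge C^{-1}|Q-c|$. Elsewhere $|Q-z|$ is bounded below. This proves (5).

We carry out Leray's reduction of the pole order [Le], keeping track of sizes. Put $v_a=\overline{\partial_aF}/|\partial F|^2$. The vector field $\xi=F\sum_av_a\,\partial/\partial X_a$ is invariant under scaling, so it descends to $\mathbb P^n$. In the chart $X_a=1$ we have
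$$\xi=F\xi',\qquad\xi'=\sum_{i\ne a}(v_i-X_iv_a)\frac{\partial}{\partial X_i},\qquad\xi'(F)=1-DFv_a.$$

Let $\phi=\psi/F^j$ be a closed form with $\psi$ smooth and $j\ge2$. Closedness means $j\,dF\wedge\psi=F\,d\psi$. Contracting this with $\xi'$, we find
$$\phi+\frac{d\iota_\xi\phi}{j-1}=\frac1{F^{j-1}}\Big(Dv_a\psi+\frac{\iota_{\xi'}d\psi}j+\frac{d\iota_{\xi'}\psi}{j-1}\Big).$$
The left side is globally defined and cohomologous to $\phi$. When $j=1$, the residue of $\phi$ is represented by the restriction of $\iota_{\xi'}\psi$ to $V_z$.

Apply this repeatedly to the form defining $[M_\alpha]_j$, on the unit polydiscs of the standard charts, which cover $\mathbb P^n$. The coefficients of the resulting residue form are polynomials of degree at most $j$ in the derivatives of the $v_i$ of order at most $j$, with bounded coefficients. By (5), each such derivative is $O(|z-c|^{-2j-2})$. The volume of $V_z$ is constant and $j\le n$. So the $L^2$-norm of the residue form is $O(|z-c|^{-2n(n+1)})$. ∎

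### 5.2. Proof of Theorem 3

Let $\lambda|dz|$ be the complete metric of curvature $-1$ on $\mathbb C\setminus\Sigma$, so that $\Delta\log\lambda=\lambda^2$. Comparison with $\mathbb C\setminus\{0,1\}$ and with a disc gives, for an absolute constant $c_0>0$,
$$c_0(1+|z|)^{-2}\le\lambda(z)\le2/\operatorname{dist}(z,\Sigma). \tag{6}$$

*Step 1: curvature.* This step is classical ([Sch], [Si, §8]). We include it to make the dependence on $K$ explicit. The flat connection decomposes as $\nabla_z=\mathcal D_z+\theta$, $\nabla_{\bar z}=\mathcal D_{\bar z}+\theta^*$. Here $\mathcal D$ preserves the Hodge metric and the Hodge decomposition, and $\theta$ lowers $p$ by one. Flatness gives
$$[\mathcal D_{\bar z},\theta]=0,\qquad[\mathcal D_z,\mathcal D_{\bar z}]=-[\theta,\theta^*].$$
For any metric connection $\mathcal D'$ and any section $s$ with $\mathcal D'_{\bar z}s=0$, the Cauchy–Schwarz inequality gives, where $s\neq0$,
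$$\tfrac12\Delta\log\|s\|\ge-\langle[\mathcal D'_z,\mathcal D'_{\bar z}]s,s\rangle/\|s\|^2. \tag{7}$$

Take $s=\theta$, with the Hilbert–Schmidt norm. Then (7) reads $\frac12\Delta\log\|\theta\|\ge\|[\theta,\theta^*]\|^2/\|\theta\|^2$. Let $\Pi$ act as multiplication by $p$ on $\mathcal H^{p,q}$. We have $\|\Pi\|^2\le K^3$ and $\operatorname{tr}(\Pi[\theta,\theta^*])=-\|\theta\|^2$. Hence $\Delta\log\|\theta\|\ge\|\theta\|^2/K^3$, and the Ahlfors–Schwarz lemma [Ah] gives
$$\|\theta\|^2\le K^3\lambda^2. \tag{8}$$

We draw two consequences. First, a flat section satisfies $|d\log\|s\||\le2\|\theta\||dz|$. So by (6) and (8), on the disc $\mathbb D=\{|z-z_0|\le\rho/2\}$ its norm stays within a factor $e^{4K^2}$ of its norm at $z_0$.

Second, the metric connection $\mathcal D'_z=\mathcal D_z-\theta$, $\mathcal D'_{\bar z}=\nabla_{\bar z}$ has $[\mathcal D'_z,\mathcal D'_{\bar z}]=-2[\theta,\theta^*]$, of operator norm at most $2\|\theta\|^2$. Apply (7) to a wedge product $\eta_I$ of $j\le K$ distinct entries of $\eta$. We obtain
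$$\Delta\log\|\eta_I\|\ge-4K^4\lambda^2. \tag{9}$$

*Step 2: growth of minors.* By (9), the function
$$v_I=\log\|\eta_I\|+4K^4\log\lambda+5K^4\sum_{c\in\Sigma}\log|z-c|$$
is subharmonic on $\mathbb C\setminus\Sigma$. By hypothesis (1) and (6), it is bounded above near $\Sigma$, so it extends subharmonically to $\mathbb C$. At infinity it is at most $5K^5\log|z|+O(1)$. Put $\delta=2^{-3K}$. The maximum principle gives
$$v_I(z)\le\max_{|\zeta-z_0|\le\delta}v_I(\zeta)+5K^5\log^+\frac{|z-z_0|}\delta. \tag{10}$$
The implied constants of hypothesis (1) have now disappeared. By (6), $|v_I-\log\|\eta_I\||\le K^{O(1)}$ on $\mathbb D$.

On $\mathbb D$ write $\eta=C(z)\mathbf e$, where $\mathbf e$ is a flat frame which is orthonormal at $z_0$. Then $C(z)=\Psi(z)C_0$, with $C_0=C(z_0)$. The coordinates of the $\eta_I$ are the $j\times j$ minors of $C(z)$. By Step 1, on $\mathbb D$ the Hodge norm on $\wedge^j\mathcal H$ agrees with the coordinate norm up to a factor $2^{K^{O(1)}}$. Also $r\delta\|A\|\le1/2$ on $\mathbb D$, so $\|\Psi\|\le2$ for $|z-z_0|\le\delta$. Therefore (10) yields
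$$\|\wedge^j(\Psi(z)C_0)\|\le e^{K_1}\|\wedge^jC_0\|\qquad(z\in\mathbb D,\ 1\le j\le r),$$
with $K_1=K^{O(1)}$.

Take a singular value decomposition $C_0=U_1\operatorname{diag}(\sigma_1,\dots,\sigma_r)U_2$, with $\sigma_1\ge\dots\ge\sigma_r>0$. Then $\|\wedge^jC_0\|=\sigma_1\cdots\sigma_j$. Let $W_j(z)$ be the wedge product of the first $j$ columns of $\Psi(z)U_1$. The vector $\sigma_1\cdots\sigma_jW_j$ is the image of a unit vector under $\wedge^j(\Psi C_0)$. Hence
$$\|W_j(z_0)\|=1,\qquad\|W_j\|\le e^{K_1}\ \text{on }\mathbb D. \tag{11}$$

*Step 3: a lower bound.* Fix $z$ with $|z-z_0|\le\rho/8$, and let $\mathfrak m(t)=\max_{|\zeta-z|\le t}\log\|W_j(\zeta)\|$. By Hadamard's three circles theorem, $\mathfrak m$ is convex in $\log t$. By (11), $\mathfrak m(\rho/8)\ge0$ and $\mathfrak m(3\rho/8)\le K_1$. Since $\delta<\rho/8$ and $\rho\le2^K$, it follows that
$$\mathfrak m(\delta)\ge-K_1\log(\rho/\delta)\ge-4KK_1.$$
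Moreover $\|W_j'\|\le r\|A\|\,\|W_j\|$, so $\log\|W_j(z)\|\ge\mathfrak m(\delta)-1$. Together with (11), this gives
$$\big|\log\|W_j(z)\|\big|\le K^{O(1)}\qquad\text{for }|z-z_0|\le\rho/8. \tag{12}$$

*Step 4: triangularization.* We finish with Perron's reduction to triangular form. On a radius $z=z_0+e^{\mathbf i\alpha}t$, $0\le t\le\rho/8$, write $\Psi U_1=\mathsf U\mathsf R$. Here $\mathsf U$ is unitary, and $\mathsf R$ is upper triangular with positive diagonal, so $\mathsf R(0)=I$. Denote $d/dt$ by a dot. The matrix
$$\mathsf B=\dot{\mathsf R}\mathsf R^{-1}=e^{\mathbf i\alpha}\mathsf U^*A\mathsf U-\mathsf U^*\dot{\mathsf U}$$
is upper triangular with real diagonal. Since $\mathsf U^*\dot{\mathsf U}$ is skew-Hermitian, $\|\mathsf B+\mathsf B^*\|\le2\|A\|$. So all entries of $\mathsf B$ have modulus at most $2^{K+1}$.

Write $\mathsf R=\mathsf D\mathsf N$, with $\mathsf D$ diagonal and $\mathsf N$ unipotent. The entries of $\mathsf D$ are $\|W_j\|/\|W_{j-1}\|$, where $W_0=1$. By (12), $\mathsf D$ and $\mathsf D^{-1}$ have norm at most $2^{K^{O(1)}}$. Finally,
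$$\dot{\mathsf N}=\mathsf D^{-1}(\mathsf B-\operatorname{diag}\mathsf B)\,\mathsf D\;\mathsf N,\qquad\mathsf N(0)=I.$$
The coefficient matrix is strictly upper triangular, of norm at most $2^{K^{O(1)}}$. The expansion of $\mathsf N$ in iterated integrals therefore stops after $r$ terms, and
$$\|\mathsf N\|\le\sum_{l<r}\big(2^{K^{O(1)}}\rho\big)^l\le2^{K^{O(1)}}.$$
Thus $\|\Psi\|=\|\mathsf D\mathsf N\|\le2^{K^{O(1)}}$. ∎
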